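\documentclass[12pt,oneside]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\pst}{\mathrm{pst}}
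\newcommand{\ur}{\mathrm{ur}}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title{Purity of conductors of de Rham local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative purity theorem for de Rham local systems on a regular $p$-adic affine formal scheme, with ramification allowed along any divisor. The Artin conductor at a point is at most the intersection number of the point with a divisor computed in codimension one, and the same holds for every partial sum of the slopes. Along each component of the special fiber, the bound is attained at classical points. The case of conductor zero is the purity of crystalline local systems. The proof rests on a maximum principle for truncated de Rham periods.
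\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

By a \textit{$p$-adic field} we mean a complete discretely valued field $F$ of mixed characteristic $(0,p)$ whose residue field is perfect. Let $V$ be a de Rham representation of $G_F = \Gal(\overline{F}/F)$ of dimension $r$. It is potentially semistable (\cite{berger}), so Fontaine's module $D_{\pst}(V)$ has dimension $r$. This module carries a finite action of inertia and a monodromy operator $N$. Using the upper ramification groups, define the \textit{slopes} $s_1(V) \geq \cdots \geq s_r(V) \geq 0$ by
\[
\#\{j : s_j(V) \leq s\} =
\begin{cases}
\dim D_{\cris}(V) & \text{if } 0 \leq s < 1,\\
\dim D_{\pst}(V)^{G_F^{(s-1)+}} & \text{if } s \geq 1,
\end{cases}
\]
and put $a_i(V) = s_1(V)+\cdots+s_i(V)$. Then $a_r(V)$ is the Artin conductor of $(D_{\pst}(V), N)$. It is zero exactly when $V$ is crystalline.

We study these numbers in families. Let $K$ be a $p$-adic field, and let $R$ be a regular domain which is flat and topologically of finite type over $\cO_K$. Fix a nonzero $f \in R$, and let $V$ be a continuous $r$-dimensional $\bQ_p$-representation of $\pi_1^{\text{\'et}}(\Spec R[1/pf])$. A \textit{trait} is a ring map $x\colon R \rightarrow \cO_F$ with $F$ a $p$-adic field and $x(f) \neq 0$. It is \textit{classical} if $F$ is finite over $K$. A trait gives a representation $V_x$ of $G_F$. Let $\Sigma$ be the set of height one primes of $R$ containing $pf$. We call $\fp \in \Sigma$ \textit{vertical} if $p \in \fp$ and \textit{horizontal} otherwise, and we write $(\fp \cdot x)$ for the length of $\cO_F/x(\fp)\cO_F$. For vertical $\fp$, let $L_{\fp}$ be the fraction field of the completion of $R_{\fp}$.

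Suppose for the moment that $f = 1$. For $R$ small over $\cO_K$, Moon proved that $V$ is crystalline once it is crystalline over $L_{\fp}$ (\cite{moon}). Tsuji had shown this earlier for de Rham $V$ (\cite[Thm.~5.4.8]{tsuji}). Du--Liu--Moon--Shimizu proved the semistable analogue on semistable formal schemes (\cite{dlms}), and Guo--Yang showed that both conditions can be tested at classical points (\cite{guo-yang}). Recently Guo extended the crystalline results to all regular $R$: crystallinity of $V$, crystallinity over every $L_{\fp}$, and crystallinity at every classical point are equivalent (\cite[Thm.~D]{guo}). These theorems give no bound when $V$ is, say, wildly ramified along some $\fp$.

\begin{ques}
Does the ramification of a de Rham local system in codimension one bound its ramification at every trait?
\end{ques}

We measure ramification in codimension one as follows. For vertical $\fp$, put
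\[
s_j(V, \fp) = \sup\{s_j(V_x) : x^{-1}(\fm_F) = \fp,\ (\fp \cdot x) = 1\}.
\]
These numbers depend only on $V|_{G_{L_{\fp}}}$. We will see that one explicit trait attains all the suprema (Proposition~\ref{prop:imperfect}). For horizontal $\fp$ with inertia group $I_{\fp}$, put $s_j(V, \fp) = 1$ if $j \leq \dim V/V^{I_{\fp}}$, and $s_j(V, \fp) = 0$ otherwise. In both cases let $a_i(V, \fp) = s_1(V, \fp)+\cdots+s_i(V, \fp)$.

\begin{thm} \label{thm:main}
Let $R$, $f$, $V$ be as above, and suppose that $V$ is de Rham at one trait. Then $V$ is de Rham at every trait, the numbers $s_j(V, \fp)$ are finite, and the following hold.
\begin{enumerate}
\item For every trait $x$ and every $1 \leq i \leq r$,
\[
a_i(V_x) \leq \sum_{\fp \in \Sigma} (\fp \cdot x)\, a_i(V, \fp).
\]
\item For every vertical $\fp$, there is a classical trait $x$ with $(\fp \cdot x) = 1$ and $(\fp' \cdot x) = 0$ for the other $\fp' \in \Sigma$, such that $s_j(V_x) = s_j(V, \fp)$ for all $j$.
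\end{enumerate}
\end{thm}

\noindent There is no condition on $p$, on the ramification of $K$, on the Hodge--Tate weights, or on the singularities of the divisor of $pf$. By (2), no vertical coefficient in (1) can be lowered. In particular, when $f = 1$, real numbers $c_{\fp}$ satisfy $a_r(V_x) \leq \sum c_{\fp}(\fp \cdot x)$ for all classical $x$ if and only if $a_r(V, \fp) \leq c_{\fp}$ for all $\fp$.

If $V$ is crystalline over $L_{\fp}$, then $a_r(V, \fp) = 0$ by Lemma~\ref{lem:transport}. So the case $f = 1$, $c_{\fp} = 0$ says that a representation which is crystalline over every $L_{\fp}$ is crystalline at every point. This is the purity theorem of Moon and Guo in pointwise form. The passage from the pointwise form to an associated $F$-isocrystal is in \cite{guo-yang} and \cite{guo}, and we do not reprove it.

There is also a logarithmic version. Put $\sw_i(V_x) = \sum_{j \leq i} \max(s_j(V_x)-1, 0)$, so that $\sw_r$ is the Swan conductor. For vertical $\fp$, let $\sw_i(V, \fp)$ be the supremum of $\sw_i(V_x)/(\fp \cdot x)$ over the traits with $x^{-1}(\fm_F) = \fp$. It is finite by Theorem~\ref{thm:main}.

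\begin{cor} \label{cor:swan}
In Theorem~\ref{thm:main}, suppose that the reduced divisor of $pf$ has simple normal crossings. Then for every trait $x$,
\[
\sw_i(V_x) \leq \sum_{\fp \text{ vertical}} (\fp \cdot x) \sw_i(V, \fp).
\]
\end{cor}

\begin{rem}
Normality of $R$ would not suffice. Let $p$ be odd and $R = \bZ_p\langle a, b\rangle/(ab-p^2)$. The quadratic character given by $\sqrt{a}$ is unramified at both vertical primes, but it is ramified at $a = b = p$.

We do not claim that the horizontal coefficients are optimal for every $V$, but they can be attained. For $R = \bZ_2\langle T\rangle$, $f = T$ and the character given by $\sqrt{T}$, the bound reads $2\val_F(2)+\val_F(x(T))$. It is an equality when $x(T)$ is a uniformizer.
\end{rem}

\begin{rem}
For $\ell$-adic sheaves on smooth varieties of characteristic $p \neq \ell$, inequalities of this shape were proved by Hu--Yang and Hu (\cite{hu-yang}, \cite{hu-log}, \cite{hu-conductor}), extending work of Deligne--Laumon and Saito. There the wild ramification at all points is read off from one finite cover. In our setting the inertia actions on the modules $D_{\pst}(V_x)$ are defined one point at a time, and no such cover is given.
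\end{rem}

The proof of (1) uses neither prisms nor the purity theorems above. Its starting point is Colmez's theorem that the Artin conductor is computed by a filtration of $\bB_{\dR}^+$ by convergence (\cite{colmez}). We prove a uniform version of it: the slopes are the growth rates of the elementary divisors of the lattices in $D_{\dR}(V)$ formed by the periods that are integral to order $n$. Regularity of $R$ yields a maximum principle for this notion of integrality. As in \cite{tsuji} and \cite{moon}, we then form a module over $R$ by intersecting local lattices, and we compare its elementary divisors at $x$ and in codimension one. Our treatment of imperfect residue fields borrows from Borger's generic residual perfection (\cite{borger}) and Saito's tangentially dominant extensions (\cite{saito}). The discs used in \S\ref{sec:slopes} are those of Abbes--Saito (\cite{abbes-saito}). The proof of (2) does use \cite{dlms}.\\

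\noindent \textbf{Notation.} For a complete discretely valued field $L$, we write $k_L$ for its residue field and $\val_L$ for its normalized valuation, extended to $\widehat{\overline{L}}$. The valuation of a vector is the least valuation of an entry. Put $k = k_K$ and $W = W(k)$, and for a $p$-adic field $F$ put $F_0 = W(k_F)[p^{-1}]$. We abbreviate $V|_{G_L}$ to $V|_L$. To \textit{shrink} $R$ is to replace it by a connected component of the $p$-adic completion $R\langle 1/h\rangle$ of a localization.

For a perfectoid $\bQ_p$-algebra $S$, put $\Ainf(S) = W(S^{\flat\circ})$, and let $\xi$ generate the kernel of $\Ainf(S) \rightarrow S^{\circ}$. We embed $\bB_{\st} = \bB_{\cris}[u]$ in $\bB_{\dR}$ by $u = \log([p^{\flat}]/p)$, which corresponds to the branch $\log p = 0$. As usual $t = \log[\epsilon]$. Divided powers are written $\gamma_m(a) = a^m/m!$, and likewise for multi-indices.

\section{Integral period rings \& growth of periods} \label{sec:periods}

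\noindent\textbf{Assumption.} In this section and the next, we assume that
\[
R = W\langle Z_1, \ldots, Z_m\rangle/(P_1, \ldots, P_c) \quad \text{with} \quad \dim R = m+1-c.
\]
Since $R$ is regular, this holds after shrinking around any point of $\Spf R$. It also holds for the ring of integers of a $p$-adic field $F$, with $W(k_F)$ in place of $W$.

\begin{defn}
Let $S$ be a perfectoid $\bQ_p$-algebra with a map $R \rightarrow S^{\circ}$, and let $J$ be the kernel of $R \otimes_W \Ainf(S) \rightarrow S^{\circ}$. We denote by $A_n(R, S)$ the $p$-adic completion of $(R \otimes_W \Ainf(S))/J^{n+1}$. We write $J$ also for the kernel of $A_n(R, S) \rightarrow S^{\circ}$.
\end{defn}

These rings are functorial in $R$ and $S$. The next lemma depends on the regularity of $R$.

\begin{lem} \label{lem:graded}
Let $n \geq 1$. The $S^{\circ}$-module $J/J^2$ is finite projective, its formation commutes with base change in $S$, and $J^i/J^{i+1} = \mathrm{Sym}^i(J/J^2)$ for $i \leq n$. If $\kappa$ is the residue field of a maximal ideal of $S^{\circ}$, then $J/J^2 \otimes \kappa$ is the cotangent space of $R \widehat{\otimes}_W W(\kappa)$ at the resulting $\kappa$-point.
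\end{lem}

\begin{proof}
Lift the image of $Z_i$ in $S^{\circ}$ to $z_i \in \Ainf(S)$, and consider the ideal $\widetilde{J} = (\xi, Z_1-z_1, \ldots, Z_m-z_m)$ of $\Ainf(S)\langle Z\rangle$. Its graded ring is the polynomial ring over $S^{\circ}$ on these generators. The field $\kappa$ is perfect, and $\Ainf(S) \rightarrow W(\kappa)$ sends $\xi$ to $p$ times a unit. Hence $\widetilde{J}/\widetilde{J}^2 \otimes \kappa$ is the cotangent space of $W(\kappa)\langle Z\rangle$ at the $\kappa$-point.

Since $k$ is perfect, the cotangent space of $W\langle Z\rangle$ at the underlying prime, tensored with $\kappa$, injects into this space. Since $R$ is regular, the $P_i$ are linearly independent in it. This holds for all $\kappa$, so the $P_i$ form a basis of a direct summand of $\widetilde{J}/\widetilde{J}^2$, and their initial forms are a regular sequence. The graded ring of $\Ainf(S)\langle Z\rangle/(P)$ is therefore the symmetric algebra of the finite projective module $\widetilde{J}/(\widetilde{J}^2, P)$. In particular $\Ainf(S)\langle Z\rangle/(\widetilde{J}^{n+1}, P)$ is $p$-complete, so it equals $A_n(R, S)$.
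\end{proof}

Thus $A_n = A_n(R, S)$ is $p$-torsion free and $A_n \cap J^i[p^{-1}] = J^i$. We call an element of $A_n[p^{-1}]$ \textit{integral} if it lies in $A_n$. A \textit{point} of $S$ is a continuous map to a complete algebraically closed nonarchimedean field $C$.

\begin{lem} \label{lem:integrality}
Let $b \in A_n(R, S)[p^{-1}]$.
\begin{enumerate}
\item Let $\Gamma$ be a set of points of $S$ such that every element of $S$ of absolute value $\leq 1$ on $\Gamma$ lies in $S^{\circ}$. If $b$ is integral at each point of $\Gamma$, then $b$ is integral.
\item Let $S = C$ and $0 \neq y \in \cO_{C^{\flat}}$. If $[y^{\delta}]b$ is integral for all positive $\delta \in \bZ[1/p]$, then $b$ is integral.
\end{enumerate}
\end{lem}

\begin{proof}
Both hypotheses survive subtracting an integral element from $b$. Suppose $b \in J^i[p^{-1}]$. By Lemma~\ref{lem:graded}, either hypothesis forces the class of $b$ in $(J^i/J^{i+1})[p^{-1}]$ to lie in $J^i/J^{i+1}$. Subtract a lift of this class, and continue by induction on $i$.
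\end{proof}

The ring $\varprojlim_n A_n(R, S)[p^{-1}]$ is the usual structural de Rham period ring. If $S$ comes from an affinoid perfectoid object of the pro-\'etale site of $\Spa(R[p^{-1}], R)$, it is the ring of sections of $\cO\mathbb{B}_{\dR}^+$. Indeed, the natural map is an isomorphism on graded pieces by Lemma~\ref{lem:graded} and \cite[Prop.~6.10]{scholze}.

For the rest of this section, let $L$ be either a $p$-adic field (with $R = \cO_L$) or $L_{\fp}$ for a vertical prime $\fp$. Let $\varpi$ be a uniformizer of $L$, and put $e = \val_L(p)$, $C = \widehat{\overline{L}}$ and $A_n = A_n(R, C)$. Then $\bB^+_L \coloneqq \varprojlim A_n[p^{-1}]$ is Fontaine's ring $\bB_{\dR}^+$ in the first case, and Brinon's analogue of it (\cite{brinon}) in the second. By Hensel's lemma, $A_n$ is an $\cO_{L^{\ur}}$-algebra and $\bB_L^+$ is an $\overline{L}$-algebra.

\begin{defn}
For $b \in \bB_L^+$, let $\mu_n(b)$ be the infimum of the integers $m$ such that the image of $\varpi^m b$ in $A_n[p^{-1}]$ is integral. The \textit{growth} of $b \neq 0$ is
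\[
\rho(b) = \limsup_{n \rightarrow \infty} \mu_n(b)/n \in [0, \infty],
\]
and $\rho(0) = 0$. For a representation $V$ of $G_L$ with a stable lattice $V^{\circ}$, we define $\mu_n$ and $\rho$ on $V \otimes \bB_L^+$ in the same way, using $V^{\circ} \otimes A_n$.
\end{defn}

The function $\mu_n$ is $G_L$-invariant and nondecreasing in $n$. It satisfies $\mu_n(\lambda b) = \mu_n(b)-\val_L(\lambda)$ for $\lambda \in L$.

\begin{lem} \label{lem:growth}
\hfill
\begin{enumerate}
\item We have $\mu_n(bb') \leq \max_{i+j=n}(\mu_i(b)+\mu_j(b'))$. In particular, the elements of growth $\leq s$ form an $L^{\ur}$-algebra.
\item If $b \in \bB_L^+$ maps into $(p, J^q) \subset A_n$, then $\mu_n(\gamma_m(b)) \leq en/q$ for all $m$.
\item Every $b \in \varphi^m(\bA_{\cris}(\cO_C))$ satisfies $\mu_n(b) \leq en/p^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Using $A_n \cap J^i[p^{-1}] = J^i$ and induction on $n$, we can write the image of $b$ in $A_n[p^{-1}]$ as $\sum_{i \leq n} \varpi^{-\mu_i(b)}b_i$ with $b_i \in J^i$. This gives (1). For (2), write $b = py+b'$ with $b' \in J^q$. The divided powers of $py$ are integral, $\gamma_a(b')$ vanishes for $a > n/q$, and $\val_L(a!) \leq ea$. Finally (3) follows from (2), since $\varphi^m(\xi) \equiv \xi^{p^m} \bmod p$.
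\end{proof}

\section{Slopes \& growth of periods} \label{sec:slopes}

Let $V$ be a de Rham representation of $G_L$, with $L$ as above. It becomes semistable over a finite Galois extension $L'$, by \cite{berger} in the perfect residue field case and by \cite{morita}, \cite{ohkubo} in general. We call $V$ \textit{effective} if the elements of $D_{\st}(V|_{L'})$ have coefficients in the positive semistable period ring, in which $t$ is not inverted. Every sufficiently negative Tate twist of $V$ is effective, and twisting does not change slopes.

We begin with a $p$-adic field $F$. For $0 \leq s < 1$, put $F^{(s)} = F^{\ur}$ and $D^{(s)} = D_{\pst}(V)^{N=0}$. For $s \geq 1$, let $F^{(s)}$ be the fixed field of $G_F^{(s-1)+}$, and put $D^{(s)} = D_{\pst}(V)$. Part (1) below is a variant of the main result of \cite{colmez}. What we need in families is the uniform estimate (2).

\begin{prop} \label{prop:perfect}
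Let $V$ be an effective de Rham representation of $G_F$.
\begin{enumerate}
\item The elements of $D_{\dR}(V) \otimes_F \overline{F}$ of growth $\leq s$ are exactly those of $D^{(s)} \otimes_{F_0^{\ur}} F^{(s)}$. Hence $D_{\dR}(V)$ has a basis $v_1, \ldots, v_r$, adapted to the filtration by growth, with $\rho(v_j) = s_j(V)$.
\item Fix such a basis and $\varepsilon > 0$. There is a constant $c$ such that, for all large $n$ and all $\lambda_j \in F$,
\[
\mu_n\Bigl(\sum_j \lambda_j v_j\Bigr) \leq 0 \quad \Longrightarrow \quad \val_F(\lambda_j) \geq (s_j(V)-\varepsilon)n-c \ \text{ for all } j.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $E/F$ be any finite Galois extension over which $V$ is semistable. A finite unramified extension of $F$ changes neither $\mu_n$ nor the slopes, so we may assume that $E/F$ is totally ramified. Let $G$ be its Galois group, let $\alpha$ be a uniformizer of $E$, and let $g \in \cO_F[z]$ be the minimal polynomial of $\alpha$. Write $\val = \val_F$. For $1 \neq \sigma \in G$, put
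\[
\beta(\sigma) = \sum_{\tau \in G} \min\bigl(\val(\tau\alpha-\alpha), \val(\sigma\alpha-\alpha)\bigr) \geq 1.
\]
By the formula for the Herbrand function, $\sigma \in G^w$ if and only if $\beta(\sigma) \geq w+1$. So $E \cap F^{(s)}$ is the fixed field of the elements $\sigma$ with $\beta(\sigma) > s$.

\smallskip
\noindent\textit{Step 1: functions on a disc.} Send $z$ to $[\alpha^{\flat}]$. By Lemma~\ref{lem:graded}, $g([\alpha^{\flat}])$ generates $J$. Thus $A_n$ is an algebra over $\fS_n = \cO_F[z]/(g^{n+1})$, and $\bB_{\dR}^+$ is an algebra over
\[
\widehat{\fS} = \varprojlim \fS_n[p^{-1}] = E[\![z-\alpha]\!].
\]
Choose a topological basis of $\cO_C$ over $\cO_E$ and lift it to $\Ainf(C)$. By d\'evissage, it is a topological basis of $A_n$ over $\fS_n$ for every $n$. The coordinates in this basis are $\widehat{\fS}$-linear maps $\mathrm{pr}_{\iota}\colon \bB_{\dR}^+ \rightarrow \widehat{\fS}$. They are jointly injective and do not increase $\mu_n$. Moreover, if $b = \sum b_i g^i \in \widehat{\fS}$ with $b_i \in F[z]$ of degree less than $\deg g$, then $-\mu_n(b)$ is the least Gauss valuation of $b_0, \ldots, b_n$. Hence $\rho(b) \leq s$ if and only if $b$ extends to an analytic function on
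\[
Y_{\eta} = \{z : \val(g(z)) \geq \eta\}
\]
for every rational $\eta > s$.

Over $C$, the affinoid $Y_{\eta}$ is a disjoint union of discs around the conjugates of $\alpha$. The points $\alpha$ and $\sigma\alpha$ lie in the same disc if and only if $\beta(\sigma) \geq \eta$. For $\eta < 1$ there is a single disc, and it contains $0$. For $\eta > 1$ no disc contains $0$. An element $a \in E \subset \widehat{\fS}$ is the function equal to $\sigma a$ near $\sigma\alpha$. It follows that $\rho(a) \leq s$ for $a \in E \cap F^{(s)}$. Likewise $\ell = \log[\alpha^{\flat}] = \log(z/\alpha)+\log \alpha$ is the function $\log z$, so $\rho(\ell) \leq 1$.

\smallskip
\noindent\textit{Step 2: the period matrix.} We have $\bB_{\st}^+ = \bB_{\cris}^+[\ell]$, and we normalize the monodromy operator to be $d/d\ell$. Choose a basis of $D_{\st}(V|_E)$, and regard $N$ as a nilpotent matrix over $F_0$. The period matrix of this basis is $\Pi\exp(\ell N)$, where $\Pi \in M_r(\bB_{\cris}^+)$ and $\det \Pi \neq 0$. Since $\varphi(\Pi) \in \Pi \cdot \mathrm{GL}_r(F_0)$, Lemma~\ref{lem:growth} (3) shows that the entries of $\Pi$ have growth $0$. Each $v \in D_{\dR}(V) \otimes_F E$ can be written uniquely as
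\[
v = \Pi\exp(\ell N)a, \qquad a \in E^r.
\]
With Step 1, this shows that $\rho(v) \leq s$ whenever $v \in D^{(s)} \otimes F^{(s)}$.

Fix a small rational $\varepsilon > 0$. From now on, $c$ denotes various constants independent of $n$ and $v$. We claim that for $n$ large, $\mu_n(v) \leq 0$ implies
\begin{equation} \label{eq:estimate}
\val(Na) \geq (1-3\varepsilon)n-c, \qquad \val(\sigma a-a) \geq (\beta(\sigma)-3\varepsilon)n-c \quad (\sigma \neq 1).
\end{equation}

Choose $\iota$ with $Q = \mathrm{pr}_{\iota}(\det \Pi) \neq 0$. Then $Q$ has growth $0$, so it is analytic on the open unit disc. Multiply $v$ by the adjugate of $\Pi$ and apply $\mathrm{pr}_{\iota}$. We obtain $\mu_n(Q\exp(\ell N)a) \leq \varepsilon n+c$. So there is $H \in F[z]^r$, of Gauss valuation at least $-\varepsilon n-c$, such that
\begin{equation} \label{eq:interpolation}
H \equiv Q\exp(N\log z)\,\sigma a \mod (z-\sigma\alpha)^{n+1} \qquad \text{for all } \sigma \in G.
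\end{equation}
Put $\partial = z\,d/dz$ and
\[
\Theta = Q\,\partial H-(\partial Q)H-QNH = Q^2(\partial-N)(H/Q).
\]
By \eqref{eq:interpolation}, $\Theta$ is divisible by $g^n$. On the disc $Y_{\varepsilon}$ we have $\val(\Theta) \geq -\varepsilon n-c$. Hence $\val(\Theta/g^n) \geq -2\varepsilon n-c$ there, by the maximum principle. Therefore
\begin{equation} \label{eq:theta}
\val(\Theta) \geq (\eta-2\varepsilon)n-c \quad \text{on } Y_{\eta} \qquad (\eta \geq \varepsilon).
\end{equation}

\smallskip
\noindent\textit{Step 3: monodromy and tame inertia.} Take $\eta = 1-\varepsilon$, and call a quantity \textit{small} if its valuation is at least $(1-3\varepsilon)n-c$. Inside the disc $Y_{\eta}$, fix a closed annulus of positive width which is centered at $0$, surrounds all $\sigma\alpha$, and contains no zero of $Q$. Expand $H/Q = \sum_{j \in \bZ} h_j z^j$ on this annulus. By \eqref{eq:theta}, every term $(j-N)h_j z^j$ is small there. In particular $Nh_0$ is small.

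For $j \neq 0$, the norm of $(j-N)^{-1}$ grows at most polynomially in $j$. This loss is absorbed by passing to a circle in the interior of the annulus, so $H/Q-h_0$ is small on such a circle. Then $H-Qh_0$ is small on the whole disc that the circle bounds. Let $m$ be the order of vanishing of $Q$ at $\sigma\alpha$, and take the $m$-th Taylor coefficient of $H-Qh_0$ there. For $n \geq m$, we find from \eqref{eq:interpolation} that $\exp(N\log \sigma\alpha)\,\sigma a-h_0$ is small. Since $Nh_0$ is small, so is $\sigma a-h_0$, for every $\sigma \in G$. This proves \eqref{eq:estimate} for $Na$ and for the $\sigma$ with $\beta(\sigma) = 1$.

\smallskip
\noindent\textit{Step 4: wild inertia.} Let $\beta(\sigma) > 1$, and take $\eta = \beta(\sigma)-\varepsilon > 1$. Now \textit{small} means of valuation at least $(\beta(\sigma)-3\varepsilon)n-c$. The disc of $Y_{\eta}$ around $\alpha$ has radius strictly greater than $|\sigma\alpha-\alpha|$, and $\log z$ is analytic on it. Put $\widetilde{H} = \exp(-N\log z)H$. Then
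\[
\partial(\widetilde{H}/Q) = \exp(-N\log z)\,\Theta/Q^2.
\]
In this disc, fix an annulus centered at $\alpha$ which surrounds $\sigma\alpha$ and contains no zero of $Q$. Expand $\widetilde{H}/Q$ there in powers of $z-\alpha$, with constant term $h_0$. Its derivative is small by \eqref{eq:theta}. As in Step 3, $\widetilde{H}-Qh_0$ is small on a disc containing $\alpha$ and $\sigma\alpha$. Taking Taylor coefficients at these two points, we see that $a-h_0$ and $\sigma a-h_0$ are small. This completes the proof of \eqref{eq:estimate}.

\smallskip
\noindent\textit{Step 5: conclusion.} Apply \eqref{eq:estimate} to $\varpi^{\mu_n(v)}v$. We get $\rho(v) \geq 1$ if $Na \neq 0$, and $\rho(v) \geq \beta(\sigma)$ if $\sigma a \neq a$. As $E$ can be taken arbitrarily large, the first assertion of (1) follows. By Galois descent, $(D^{(s)} \otimes F^{(s)})^{G_F}$ has dimension $\#\{j : s_j(V) \leq s\}$, which gives the second.

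For (2), suppose first that $s_j(V) > 0$. The linear form $\lambda_j$ vanishes on the elements of growth less than $s_j(V)$. These form the common kernel of the maps $v \mapsto \sigma a-a$ with $\beta(\sigma) \geq s_j(V)$, together with $v \mapsto Na$ if $s_j(V) = 1$. So $\lambda_j$ factors $F$-linearly through these maps, and \eqref{eq:estimate} applies. Suppose next that $s_j(V) = 0$. For some $n_0$, the function $\mu_{n_0}$ defines a norm on $D_{\dR}(V)$. Since $\mu_n \geq \mu_{n_0}$ for $n \geq n_0$, we get $\val(\lambda_j) \geq -c$.
\end{proof}

Now let $L = L_{\fp}$. Choose $\varpi \in R$ generating $\fp R_{\fp}$, and $T_1, \ldots, T_d \in R$ lifting a separating transcendence basis of $k_L/k$. Give $L(Y_1, \ldots, Y_d)$ the Gauss valuation. The elements $T_i-\varpi Y_i$ and $Y_i$ lift a $p$-basis of its residue field. Adjoin compatible $p$-power roots of all of them and complete. The result is a $p$-adic field $L^{\gen}$ with uniformizer $\varpi$. In it, $T_i-\varpi Y_i$ is the Teichm\"uller lift $[\overline{T}_i]$ of the residue class of $T_i$.

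\begin{lem} \label{lem:isometry}
Let $F$ be a $p$-adic field over $L$ with uniformizer $\varpi$, and choose an $L$-embedding $\overline{L} \subset \overline{F}$. The map $\bB_L^+ \rightarrow \bB_F^+$ does not increase $\mu_n$. For $F = L^{\gen}$, it preserves $\mu_n$.
\end{lem}

\begin{proof}
The first assertion is the functoriality of $A_n$. For the second, it suffices to show that the map on $J^i/J^{i+1}$ is injective with $p$-torsion free cokernel. By Lemma~\ref{lem:graded}, the module $J/J^2$ for $L$ has a basis lifting the cotangent vectors $\varpi$ and $T_i-[\overline{T}_i]$. The module for $L^{\gen}$ has a basis lifting $\varpi$. Since $T_i-[\overline{T}_i] = \varpi Y_i$ in $L^{\gen}$, the map on $J^i/J^{i+1}$ evaluates homogeneous polynomials over $\cO_C$ at a point which reduces to $(1, \overline{Y}_1, \ldots, \overline{Y}_d)$. The $\overline{Y}_i$ are algebraically independent over the residue field of $C$. So the absolute value of the result is the Gauss norm of the polynomial.
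\end{proof}

In particular $\rho(u) \leq 1$ in $\bB_L^+$. Indeed, this holds over $L^{\gen}$ by Proposition~\ref{prop:perfect}, because $u$ is a period of a semistable representation.

\begin{lem} \label{lem:transport}
Let $V$ be an effective representation of $G_L$ which is semistable over a finite extension $L'$. Let $r_0$ be the dimension of the kernel of $N$ on $D_{\st}(V|_{L'})$.
\begin{enumerate}
\item Over every $p$-adic field $E \supset L'$, the representation $V$ is semistable and effective, and the kernel of $N$ has dimension $r_0$.
\item For $0 < \varepsilon < 1$, the space $D_{\dR}(V|_{L'}) \subset V \otimes \bB_L^+$ has an $L'$-basis of elements of growth $\leq 1$, of which $r_0$ have growth $\leq \varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a Cohen subring of $\cO_{L'}$, lifts $T'_1, \ldots, T'_d$ of a $p$-basis in it, and the Frobenius with $\varphi(T'_i) = (T'_i)^p$. The integral crystalline period ring of $L'$ is the $p$-completed divided power algebra over $\bA_{\cris} = \bA_{\cris}(\cO_C)$ on the elements $T'_i-[T_i'^{\flat}]$ (\cite{brinon}). Let $M \subset D_{\st}(V|_{L'})$ consist of the elements of the form
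\[
v = \sum_{\nu} b_{\nu}\,\gamma_{\nu}(T'-[T'^{\flat}]), \qquad b_{\nu} \in V^{\circ} \otimes \bA_{\cris}[u], \quad \deg_u b_{\nu} < r, \quad b_{\nu} \rightarrow 0.
\]
This module spans $D_{\st}(V|_{L'})$ and contains no line, so it is a lattice. It is stable under the operators $\nabla_i = \partial/\partial T'_i$.

Let $q = p^m$. Let $\tau = (\tau_i)$ be a tuple in $\cO_{L'}$ or $\cO_E$ with $\tau_i \equiv (T'_i)^q \bmod p^2$. Put
\begin{equation} \label{eq:transport}
w(v) = \sum_{\nu} \gamma_{\nu}(\tau-T'^q)\,\varphi^m(\nabla^{\nu}v) = \sum_{\nu} \varphi^m(b_{\nu})\,\gamma_{\nu}(\tau-[T'^{\flat}]^q).
\end{equation}
Both series converge in each $V \otimes A_n[p^{-1}]$, and they agree by the addition formula for divided powers. The first expression shows that $w(v)$ lies in $D_{\dR}(V|_{L'})$, resp.\ $D_{\dR}(V|_E)$. It also shows that $w(v) \equiv \varphi^m(v)$ modulo $p$ times the lattice spanned by $\varphi^m(M)$. Since $\varphi^m$ takes bases to bases, $w$ takes any basis of $M$ to a basis.

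For (1), take $m$ large, and let $\tau_i \in W(k_E)$ be the Teichm\"uller lift of the residue class of $(T'_i)^q$. Then $\tau_i-[T_i'^{\flat}]^q \in (p, \xi)$, so the second expression puts $w(v)$ in $V \otimes \bB_{\st}^+$. Thus $V|_E$ is semistable and effective. Moreover $Nw(v) = p^m w(Nv)$. Applying $w$ to bases of $M \cap \ker N$ and of $M \cap \mathrm{im}\, N$, we see that the rank of $N$ is unchanged.

For (2), note that $k_{L'}$ is purely inseparable over the residue field of $L' \cap L^{\ur}$. So there are a power $q_0$ of $p$ and integers $\tau_i^0$ of $L' \cap L^{\ur}$ with $\tau_i^0 \equiv (T'_i)^{q_0} \bmod p^2$. Take $q \geq q_0$ and $\tau_i = (\tau_i^0)^{q/q_0}$. In the ring $A_n$ for $L$, we have $\tau_i^0-[T_i'^{\flat}]^{q_0} \in (p, J)$, and hence $\tau_i-[T_i'^{\flat}]^q \in (p, J^{q/q_0})$. By \eqref{eq:transport} and Lemma~\ref{lem:growth}, $w(v)$ is a polynomial in $u$ whose coefficients have growth at most $eq_0/q$. It does not involve $u$ if $Nv = 0$. Now take $q$ large, and apply $w$ to a basis of $M$ containing a basis of $M \cap \ker N$.
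\end{proof}

\begin{prop} \label{prop:imperfect}
Let $V$ be an effective de Rham representation of $G_L$. Then $s_j(V, \fp) = s_j(V|_{L^{\gen}})$, and $D_{\dR}(V)$ has an $L$-basis $v_1, \ldots, v_r$ with $\rho(v_j) = s_j(V, \fp)$.
\end{prop}

\begin{proof}
Put $F = L^{\gen}$ and fix $s > 0$. Let $L^{(s)} \subset \overline{L}$ and $M^{(s)} \subset D_{\dR}(V) \otimes_L \overline{L}$ be the sets of elements of growth $\leq s$. Both are $G_L$-stable. By Lemma~\ref{lem:isometry} and Proposition~\ref{prop:perfect}, applied to $\bQ_p$ and to $V|_F$,
\[
L^{(s)} = \overline{L} \cap F^{(s)}, \qquad M^{(s)} = (D_{\dR}(V) \otimes_L \overline{L}) \cap (D^{(s)} \otimes F^{(s)}).
\]
By Lemma~\ref{lem:transport}, $M^{(s)}$ contains $\dim D^{(s)}$ elements which are linearly independent over $\overline{L}$. They remain independent over $\overline{F}$, since $D_{\dR}(V) \otimes_L F = D_{\dR}(V|_F)$. So they form an $F^{(s)}$-basis of $D^{(s)} \otimes F^{(s)}$, and hence an $L^{(s)}$-basis of $M^{(s)}$. The map $G_{F^{(s)}} \rightarrow G_{L^{(s)}}$ is surjective, because $L^{(s)} = \overline{L} \cap F^{(s)}$. Galois descent now gives
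\[
\dim_L (M^{(s)})^{G_L} = \dim_{L^{(s)}} (M^{(s)})^{G_{L^{(s)}}} = \dim\, (D^{(s)})^{G_{F^{(s)}}} = \#\{j : s_j(V|_F) \leq s\}.
\]
This holds for all $s > 0$, so there is a basis with $\rho(v_j) = s_j(V|_F)$.

Let $F'$ be any $p$-adic field over $L$ with uniformizer $\varpi$. The $v_j$ give a basis of $D_{\dR}(V|_{F'})$, and their growth does not increase. By Proposition~\ref{prop:perfect}, $s_j(V|_{F'}) \leq s_j(V|_F)$.
\end{proof}

\section{Purity of conductors} \label{sec:purity}

We now prove Theorem~\ref{thm:main} and Corollary~\ref{cor:swan}. Let $X = \Spa(R[p^{-1}], R)$, let $Z \subset X$ be the reduced zero locus of $f$, and let $U = X \setminus Z$. Then $U$ is smooth and connected. A stable lattice $V^{\circ} \subset V$ defines a $\bZ_p$-local system $\mathbb{L}$ on $U$.

Let $F$ be a $p$-adic field, and let $F' = F \otimes_{W(k_F)} W(k')$ for a perfect extension $k'/k_F$. A representation of $G_F$ is de Rham if and only if it is de Rham over $F'$, since Fontaine's module $D_{\mathrm{dif}}$ and its connection commute with this base change (\cite{fontaine}). Its slopes over $F$ and $F'$ agree, since $D_{\pst}$ and the ramification groups also commute with it.

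\begin{lem} \label{lem:de-rham}
If $V$ is de Rham at one trait, then $\mathbb{L}$ is a de Rham local system. In particular, $V$ is de Rham at every trait and over every $L_{\fp}$.
\end{lem}

\begin{proof}
By \cite[Thm.~3.9]{liu-zhu}, a local system on a connected smooth rigid space is de Rham if it is so at one classical point. Let $x\colon R \rightarrow \cO_F$ be the given trait. After base change from $W$ to $W(k_F)$ it becomes a classical point, so $\mathbb{L}$ becomes de Rham on the connected component containing $x$. This component has a classical point above any given classical point $y$ of $U$. By the preceding paragraph $V_y$ is de Rham, and we apply \cite{liu-zhu} again. The last assertion follows by specializing the comparison isomorphism.
\end{proof}

By Proposition~\ref{prop:imperfect}, the numbers $s_j(V, \fp)$ are finite. We next reduce to a situation in which reflexive modules are free at the center of $x$.

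\begin{lem} \label{lem:reduction}
It suffices to prove Theorem~\ref{thm:main} (1) when the prime $\fq = x^{-1}(\fm_F)$ has height $2$, the divisor $Z$ is smooth, and $R$ satisfies the assumption of \S\ref{sec:periods}.
\end{lem}

\begin{proof}
Consider a map $R \rightarrow R'$ of rings of our kind, where $K$ may be enlarged and $f$ stays nonzero. Suppose that every height one prime $\fp' \ni pf$ of $R'$ lies over some $\fp \in \Sigma$ with ramification index $1$. Then $a_i(V, \fp') \leq a_i(V, \fp)$ by definition, and $\fp R'$ is the product of the $\fp'$ over $\fp$. So the inequality for a trait of $R'$ implies the inequality for its restriction to $R$.

This applies to shrinking, to $R\langle Y\rangle$, and to a connected component of $R \widehat{\otimes}_W W(k_F)$. In the last case we use that $k$ and $K$ are perfect, so that reduced divisors stay reduced. Sending $Y$ to a uniformizer, we may therefore assume that $x$ is surjective and $\dim R \geq 2$. After shrinking, $\ker x$ is generated by a regular sequence $t_1, \ldots, t_m$.

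Let $R'$ be the $p$-adic completion of $R[t_2/t_1, \ldots, t_m/t_1]$. This is a completed chart of the blow-up of a regular scheme along a regular center. Hence $R'$ is regular, and $R'/t_1R' = \cO_F\langle S_2, \ldots, S_m\rangle$. The exceptional divisor is not contained in the divisor of $pf$, the blow-up is an isomorphism elsewhere, and completion is a regular map by excellence. So the observation above applies to $R'$, or rather to its component containing the exceptional divisor.

Let $k'$ be the perfection of $k_F(S_2, \ldots, S_m)$. Sending $S_i$ to $[S_i]$ defines a trait $R' \rightarrow \cO_F \otimes_{W(k_F)} W(k')$ above $x$, with the same slopes and the same intersection numbers on $R$. Its center $\fq = (t_1, Y)$ has height $2$. Finally, the generic points of the singular locus of $Z$ have height at least $2$ and do not contain $p$. None of them is contained in $\fq$, so we can remove them by shrinking.
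\end{proof}

Assume that we are in the situation of Lemma~\ref{lem:reduction}. The local system $\mathbb{L}$ extends to the Kummer \'etale site of $(X, Z)$ (\cite[Cor.~6.3.4]{dllz-foundations}). By \cite[Thm.~1.7]{dllz}, the sheaf $D_{\dR, \log}(\mathbb{L})$ is a filtered vector bundle on $X$ which extends $D_{\dR}(\mathbb{L})$. It has an integrable logarithmic connection $\nabla$, whose residue $\Res$ has eigenvalues in $\bQ \cap [0, 1)$. Let $D$ be its module of global sections, a finite projective $R[p^{-1}]$-module. After a Tate twist, we may assume that $\mathrm{Fil}^0 D = D$, and that $V$ is effective at $x$ and over each $L_{\fp}$.

We recall the local form of the periods (\cite[\S 2.3]{dllz}). Near any point of $X$, choose \'etale coordinates $T_1, \ldots, T_d \in R$ such that $Z$ is defined by $T_1$ (a unit if the point is not on $Z$) and the other $T_i$ are units. Take a pro-Kummer \'etale affinoid perfectoid cover of a small affinoid neighborhood, with ring $S$, on which $\mathbb{L}$ is trivial and the $T_i^{\flat}$ exist. There
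\[
\cO\mathbb{B}_{\dR, \log}^+ = \bB_{\dR}^+(S)[\![y_1, \ldots, y_d]\!], \qquad T_i = [T_i^{\flat}]\exp(y_i),
\]
and $T_i\,\partial/\partial T_i$ acts as $\partial/\partial y_i$. Let $\psi(v)$ be the value at $y = 0$ of a section $v$ of $D_{\dR, \log}(\mathbb{L})$. Since $\mathrm{Fil}^0 D = D$, it lies in $V \otimes \bB_{\dR}^+(S)$. The same is true for the logarithmic derivatives of $v$, so $v$ is a section of $V \otimes \cO\mathbb{B}_{\dR, \log}^+$.

Thus, at each point $R \rightarrow \cO_C$ of $U$, an element $v \in D$ has an image in $V^{\circ} \otimes A_n(R, C)[p^{-1}]$. We say that $v$ is \textit{$n$-integral} at the point if this image lies in $V^{\circ} \otimes A_n(R, C)$.

\begin{lem} \label{lem:bounded}
Let $v \in D$. Suppose that $\nabla_{\delta_1}\cdots\nabla_{\delta_m}v \in D$ for all $m \leq n$ and all continuous $K$-derivations $\delta_i$ of $R[p^{-1}]$. Then there is $c$ such that $p^c v$ is $n$-integral at every point of $U$.
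\end{lem}

\begin{proof}
As $X$ is quasi-compact, we may work in one of the neighborhoods above. Away from $Z$, Taylor's formula in the coordinates $T_i$ gives
\[
v = \sum_{\nu} \psi\bigl((\partial/\partial T)^{\nu}v\bigr)\,\gamma_{\nu}(T-[T^{\flat}]).
\]
The elements $T_i-[T_i^{\flat}]$ lie in $J \subset A_n$, so only the terms with $|\nu| \leq n$ matter. For these, $(\partial/\partial T)^{\nu}v$ has no pole along $Z$. Hence its image under $\psi$, taken modulo $\xi^{n+1}$, lies in $V^{\circ} \otimes (\Ainf(S)/\xi^{n+1})[p^{-1}]$. One power of $p$ clears these finitely many denominators.
\end{proof}

The next lemma is a form of the compatibility with nearby cycles in \cite{dllz}. We include a proof of the statement we need.

\begin{lem} \label{lem:residue}
For horizontal $\fp$, the kernel of $\Res$ along $\fp$ has rank $\dim V^{I_{\fp}}$.
\end{lem}

\begin{proof}
The residue is horizontal along $Z$, so its powers have constant rank on the component defined by $\fp$. Take a point $S \rightarrow C$ above this component. Evaluation at $y = 0$ gives a ring map $R[p^{-1}] \rightarrow \bB_{\dR}^+(C)$ which kills the ideal of $Z$. It also gives a linear map
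\[
\psi\colon D \otimes \bB_{\dR}(C) \rightarrow V \otimes \bB_{\dR}(C).
\]
On the line $y_2 = \cdots = y_d = 0$, a section $v$ equals $\psi(\exp(y_1\Res)v)$. A generator $\sigma$ of $I_{\fp} \cong \widehat{\bZ}(1)$ fixes $v$. Suitably normalized, it sends $y_1$ to $y_1-t$. Hence
\[
\sigma \circ \psi = \psi \circ \exp(t\Res).
\]
So $\psi$ maps the generalized kernel of $\Res$ to $V^{\mathrm{un}} \otimes \bB_{\dR}(C)$, where $V^{\mathrm{un}}$ is the generalized kernel of $\sigma-1$. It suffices to show that this map is bijective.

The pairing between $D_{\dR, \log}(\mathbb{L})$ and $D_{\dR, \log}(\mathbb{L}^{\vee})$ is horizontal, and it is perfect away from $Z$. Both bundles have exponents in $[0, 1)$, and a formal meromorphic connection has at most one logarithmic lattice with nilpotent residue. So the pairing is perfect on the generalized kernels of the residues. It is compatible with $\psi$, which proves injectivity.

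For surjectivity, let $m$ be a common denominator of the exponents, and let $P$ be the permutation local system on the $m$-th roots of $T_1$. The exponents of $P$ are the $j/m$ with $0 \leq j < m$. So for $V \otimes P$, the generalized kernel of the residue has rank $r$. On the other hand $\dim (V \otimes P)^{\mathrm{un}} \leq r$. The injective map for $V \otimes P$ is therefore bijective, and $V$ is a direct summand of $V \otimes P$.
\end{proof}

Fix $\varepsilon > 0$. For each $\fp \in \Sigma$ and $n \geq 0$, we define a lattice $\Lambda_{n, \fp}$ over the completion $\widehat{R}_{\fp}$.

Suppose that $\fp$ is vertical. Take the basis $v_j$ of $D \otimes L_{\fp} = D_{\dR}(V|_{L_{\fp}})$ given by Proposition~\ref{prop:imperfect}. After scaling it by a power of $p$, we have $\mu_n(v_j) \leq (s_j(V, \fp)+\varepsilon)n$ for all $n$. Put
\[
\Lambda_{n, \fp} = \bigoplus_j \fp^{\lceil (s_j(V, \fp)+\varepsilon)n \rceil}\widehat{R}_{\fp}\,v_j.
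\]
Then $\mu_n \leq 0$ on $\Lambda_{n, \fp}$.

Suppose that $\fp$ is horizontal, with coordinates $T_i$ as above. No eigenvalue of $\Res$ is a negative integer. So each element of $\ker(\Res)$ lifts uniquely to a solution of $\partial v/\partial T_1 = 0$ in $D \otimes \widehat{R}_{\fp}$. By integrability, the space of solutions is stable under the other $\partial/\partial T_i$. By Lemma~\ref{lem:residue}, we can choose a basis $v_j$ of $D \otimes \widehat{R}_{\fp}$ such that the $v_j$ with $s_j(V, \fp) = 0$ form a basis of this space. Put
\[
\Lambda_{n, \fp} = \bigoplus_j \fp^{s_j(V, \fp)n}\widehat{R}_{\fp}\,v_j.
\]
Then $\Lambda_{0, \fp} = D \otimes \widehat{R}_{\fp}$, and $\nabla_{\delta}\Lambda_{n, \fp} \subset \Lambda_{n-1, \fp}$ for $n \geq 1$ and every derivation $\delta$.

Now consider
\[
\Lambda_n \coloneqq \{v \in D : v \in \Lambda_{n, \fp} \text{ for all } \fp \in \Sigma\}.
\]
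By \cite[Ch.~VII, \S 4.3]{bourbaki}, this is a finite reflexive $R$-module. Its completion at $\fp \in \Sigma$ is $\Lambda_{n, \fp}$, and it agrees with $D$ at all other primes of height one.

\begin{prop} \label{prop:maximum}
Every $v \in \Lambda_n$ is $n$-integral at every point of $U$.
\end{prop}

\begin{proof}
The conditions at the horizontal primes imply the hypothesis of Lemma~\ref{lem:bounded}. So $p^c v$ is $n$-integral on $U$ for some integer $c \geq 0$. The conditions at the vertical primes say that $v$ itself is $n$-integral at the points $\Spa L_{\fp}$. These points form the Shilov boundary of $X$ (\cite[Prop.~2.4.4]{berkovich}).

Consider the affinoid $U_m = \{|f| \geq |p|^m\} \subset X$. By the local maximum principle (\cite[\S 2.5]{berkovich}), a point of its Shilov boundary either lies in the Shilov boundary of $X$ or satisfies $|f| = |p|^m$. Let $S$ be the completed ring of the universal pro-finite \'etale cover of a connected component of $U_m$. It is perfectoid, by the proof of \cite[Prop.~4.8]{scholze}. The local system $\mathbb{L}$ is trivial on this cover, and $f^{\flat}$ exists in $S^{\flat\circ}$. The Shilov boundary of a finite \'etale cover is the preimage of the Shilov boundary. So Lemma~\ref{lem:integrality} (1) applies to the set $\Gamma$ of points of $S$ above the Shilov boundary of $U_m$.

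Let $\delta \in \bZ[1/p]$ be positive, and suppose that $m\delta \geq n+c$. Since $[p^{\flat}] \in (p, J)$, we have $[p^{\flat}]^{n+c} \in p^c A_n$. Hence $[(f^{\flat})^{\delta}]$ is divisible by $p^c$ at every point where $|f| = |p|^m$. It follows that $[(f^{\flat})^{\delta}]v$ is integral on $\Gamma$, and therefore on $S$.

A given point of $U$ lies in $U_m$ for all large $m$. So $[(f^{\flat})^{\delta}]v$ is integral at that point for every $\delta$, and we conclude by Lemma~\ref{lem:integrality} (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (1)]
The ring $R_{\fq}$ is regular of dimension $2$, so the reflexive modules $(\Lambda_n)_{\fq}$ are free. Put $m_{\fp} = \sum_{j \leq i} \lceil (s_j(V, \fp)+\varepsilon)n \rceil$. Then
\begin{equation} \label{eq:exterior}
\Bigl(\prod_{\fp \in \Sigma} \fp^{m_{\fp}}\Bigr) \cdot {\bigwedge}^i (\Lambda_0)_{\fq} \subset {\bigwedge}^i (\Lambda_n)_{\fq}.
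\end{equation}
Indeed, the right side is free over a normal ring, so the inclusion can be checked at primes of height one. There it holds by construction.

Specialize \eqref{eq:exterior} along $x\colon R_{\fq} \rightarrow \cO_F$. Since $\Lambda_0[p^{-1}] = D$, the image of $\Lambda_0$ spans a lattice in $D_{\dR}(V_x)$, and this lattice does not depend on $n$. By Proposition~\ref{prop:maximum} and the map $A_n(R, C) \rightarrow A_n(\cO_F, C)$, we have $\mu_n \leq 0$ on the $\cO_F$-span of the image of $\Lambda_n$. Let $v_j$ be the basis of $D_{\dR}(V_x)$ in Proposition~\ref{prop:perfect}, and compare the coefficients of $v_1 \wedge \cdots \wedge v_i$ on the two sides. Part (2) of that proposition gives
\[
\sum_{\fp \in \Sigma} m_{\fp}\,(\fp \cdot x) \geq (a_i(V_x)-i\varepsilon)n-c
\]
for large $n$, with $c$ independent of $n$. Divide by $n$, let $n \rightarrow \infty$, and then let $\varepsilon \rightarrow 0$.
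\end{proof}

We now drop the assumptions of Lemma~\ref{lem:reduction}. To prove (2), we first obtain equality after tensoring with a regular representation, and then use (1) to pass to a direct summand.

\begin{proof}[Proof of Theorem~\ref{thm:main} (2)]
Put $L = L_{\fp}$. Shrink $R$ so that $\Sigma = \{\fp\}$, $\fp = (\varpi)$, and the elements $T_i$ defining $L^{\gen}$ are units which give \'etale coordinates on $R/\varpi$. Let $L'/L$ be a finite Galois extension over which $V$ is semistable, with group $G$. By Epp's theorem (\cite{epp}), we may enlarge $L'$ so that it shares a uniformizer with a subfield $K'$ finite over $K$.

The colimit of the rings $R\langle 1/h\rangle$ for $h \notin \fp$ is a henselian discrete valuation ring with completion $\cO_L$. So after shrinking, $\cO_{L'}$ comes from a finite $R$-algebra $R'$ which is formally smooth over $\cO_{K'}$, with $R'[p^{-1}]$ Galois over $R[p^{-1}]$. By the purity theorem of \cite{dlms}, $V$ is a semistable local system over $R'$. Its monodromy operator is a horizontal endomorphism of the associated isocrystal, so it has the same rank at all traits (see \cite{guo-yang} and \cite[\S 1]{diao-yao}).

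Let $P$ be the regular representation of $G$. For any trait $x$, inertia acts on $D_{\pst}(V_x)$ through its image in $G$, and $D_{\pst}(P_x)$ is free over the group algebra of this image. As a representation of inertia, $D_{\pst}(V_x \otimes P_x)$ is therefore a sum of $r$ copies of $D_{\pst}(P_x)$. Its kernel of $N$ is a sum of $\dim \ker N$ copies. Hence the slopes of $(V \otimes P)_x$ are determined by those of $P_x$.

We next find a classical trait at which $P$ has the same slopes as over $L^{\gen}$. Let $\widetilde{R}$ be the $p$-adic completion of
\[
R\langle Y_1, \ldots, Y_d\rangle[(T_i-\varpi Y_i)^{1/p^{\infty}}, Y_i^{1/p^{\infty}} : 1 \leq i \leq d].
\]
Then $B = \widetilde{R}/\varpi$ is the perfection of $(R/\varpi)[Y_1, \ldots, Y_d]$, and $\widetilde{R}$ is free over $W(B)$ with basis $1, \varpi, \ldots, \varpi^{e-1}$, where $e = \val_L(p)$. For a closed point $b$ of $\Spec B$, the ring $\widetilde{R} \otimes_{W(B)} W(k(b))$ is thus a discrete valuation ring with uniformizer $\varpi$. It defines a classical trait $x_b$ with $(\fp \cdot x_b) = 1$.

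The colimit of the rings $\widetilde{R}\langle 1/h\rangle$ for $h \notin \varpi\widetilde{R}$ is a henselian discrete valuation ring with completion $\cO_{L^{\gen}}$. Each factor of its normalization in the cover $R'[p^{-1}]$ is obtained from a finite \'etale extension by adjoining a root $\alpha$ of an Eisenstein polynomial. This presentation descends to some $\widetilde{R}\langle 1/h\rangle$. So do the action of $G$ and, for $\sigma \neq 1$ in the inertia group, the expression of $\sigma\alpha-\alpha$ as a unit times a power of $\alpha$. For $x = x_b$ with $h(b) \neq 0$, the inertia group and its ramification filtration are then the same at $x$ as over $L^{\gen}$. So $P$, and hence $V \otimes P$, has the same slopes at $x$ as over $L^{\gen}$.

For $s \geq 0$ and a de Rham representation $V'$, put
\[
\Phi_s(V') = \sum_j \max(s_j(V')-s, 0) = \max_{i \geq 0}\,(a_i(V')-is),
\]
where $a_0 = 0$. This quantity is additive in direct sums. By part (1) and Proposition~\ref{prop:imperfect}, we have $\Phi_s(V'_x) \leq \Phi_s(V'|_{L^{\gen}})$ for every direct summand $V'$ of $V \otimes P$. Equality holds for $V \otimes P$ itself, so it holds for the summand $V$. The functions $\Phi_s$ determine the slopes, so $s_j(V_x) = s_j(V, \fp)$ for all $j$.
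\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:swan}]
Working near the center of $x$, we may choose a generator $t_{\fp}$ of each $\fp \in \Sigma$. Let $m$ be prime to $p$. The ring $R' = R[t_{\fp}^{1/m} : \fp \in \Sigma]$ is regular. The trait $x$ lifts to a trait $x'$ of $R'$ with values in a tame extension of $F$, say of ramification index $e'$. Then
\[
e'\sw_i(V_x) = \sw_i(V_{x'}) \leq a_i(V_{x'}).
\]
The primes $\fp'$ above $\fp$ have ramification index $m$, and $\sum_{\fp' \mid \fp} (\fp' \cdot x') = e'(\fp \cdot x)/m$. By definition, $a_i(V, \fp') \leq i+m\sw_i(V, \fp)$ if $\fp$ is vertical, and $a_i(V, \fp') \leq i$ if $\fp$ is horizontal. Theorem~\ref{thm:main} (1) for $R'$ therefore gives
\[
\sw_i(V_x) \leq \sum_{\fp \text{ vertical}} (\fp \cdot x)\sw_i(V, \fp)+\frac{i}{m}\sum_{\fp \in \Sigma} (\fp \cdot x).
\]
Letting $m \rightarrow \infty$ proves the corollary.
\end{proof}

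\begin{thebibliography}{DLLZ23b}

\bibitem[AS02]{abbes-saito}
A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002).

\bibitem[Ber02]{berger}
L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. \textbf{148} (2002).

\bibitem[Ber90]{berkovich}
V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. \textbf{33}, Amer. Math. Soc., 1990.

\bibitem[Bor04]{borger}
J.~Borger, \emph{Conductors and the moduli of residual perfection}, Math. Ann. \textbf{329} (2004).

\bibitem[Bou]{bourbaki}
N.~Bourbaki, \emph{Alg\`ebre commutative}, Chapitre VII.

\bibitem[Bri06]{brinon}
O.~Brinon, \emph{Repr\'esentations cristallines dans le cas d'un corps r\'esiduel imparfait}, Ann. Inst. Fourier \textbf{56} (2006).

\bibitem[Col08]{colmez}
P.~Colmez, \emph{Conducteur d'Artin d'une repr\'esentation de de Rham}, Ast\'erisque \textbf{319} (2008), 187--212.

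\bibitem[DLLZ23a]{dllz-foundations}
H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu, \emph{Logarithmic adic spaces: some foundational results}, in: $p$-adic Hodge theory, singular varieties, and non-abelian aspects, Springer, 2023.

\bibitem[DLLZ23b]{dllz}
H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[DY25]{diao-yao}
H.~Diao and Z.~Yao, \emph{Monodromy and rigidity of crystalline local systems}, arXiv:2509.19813.

\bibitem[DLMS24]{dlms}
H.~Du, T.~Liu, Y.~S.~Moon, and K.~Shimizu, \emph{Log prismatic $F$-crystals and purity}, arXiv preprint, 2024.

\bibitem[Epp73]{epp}
H.~Epp, \emph{Eliminating wild ramification}, Invent. Math. \textbf{19} (1973).

\bibitem[Fon04]{fontaine}
J.-M.~Fontaine, \emph{Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque \textbf{295} (2004).

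\bibitem[Guo26]{guo}
H.~Guo, \emph{Ogus's conjecture on $F$-isocrystals}, arXiv:2606.22637.

\bibitem[GY24]{guo-yang}
H.~Guo and Z.~Yang, \emph{Pointwise criteria of $p$-adic local systems}, arXiv:2409.19742.

\bibitem[Hu17]{hu-log}
H.~Hu, \emph{Logarithmic ramifications of \'etale sheaves by restricting to curves}, arXiv:1704.04734.

\bibitem[Hu21]{hu-conductor}
H.~Hu, \emph{Semi-continuity of conductors, and ramification bound of nearby cycles}, arXiv:2102.06105.

\bibitem[HY15]{hu-yang}
H.~Hu and E.~Yang, \emph{Semi-continuity for total dimension divisors of \'etale sheaves}, arXiv:1511.04866.

\bibitem[LZ17]{liu-zhu}
R.~Liu and X.~Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Moo22]{moon}
Y.~S.~Moon, \emph{A note on purity of crystalline local systems}, arXiv preprint, 2022.

\bibitem[Mor14]{morita}
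K.~Morita, \emph{Crystalline and semi-stable representations in the imperfect residue field case}, Asian J. Math. \textbf{18} (2014).

\bibitem[Ohk13]{ohkubo}
S.~Ohkubo, \emph{The $p$-adic monodromy theorem in the imperfect residue field case}, Algebra Number Theory \textbf{7} (2013).

\bibitem[Sai23]{saito}
T.~Saito, \emph{Graded quotients of ramification groups of local fields with imperfect residue fields}, Amer. J. Math. \textbf{145} (2023).

\bibitem[Sch13]{scholze}
P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, ibid. \textbf{4} (2016).

\bibitem[Tsu]{tsuji}
T.~Tsuji, \emph{Crystalline sheaves and filtered convergent $F$-isocrystals on log schemes}, preprint.

\end{thebibliography}

\end{document}
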